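# Locally CAT(−1) manifolds with sphere boundary and no Riemannian metric of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct a closed smooth $n$-manifold $M$ with a piecewise hyperbolic locally CAT(−1) metric, but with no Riemannian metric of nonpositive sectional curvature. Its universal cover is diffeomorphic to $\mathbb R^n$ and has boundary $S^{n-1}$. In fact $\pi_1M$ does not embed, even virtually, in the fundamental group of any complete nonpositively curved Riemannian manifold. The earlier four-dimensional examples all depend on flats, and ours have none.

## 1. Introduction

### Previous results

In dimensions at most 3, every closed locally CAT(0) manifold has a Riemannian metric of nonpositive curvature. Davis and Januszkiewicz [DJ] gave counterexamples in dimensions at least 5. The obstructions in those dimensions, surveyed in [DJL, §2], are topological: the manifold is not smoothable, or its universal cover is not $\mathbb R^n$, or its boundary at infinity is not a sphere. Some of these examples are locally CAT(−1).

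In dimension 4 the universal cover is always homeomorphic to $\mathbb R^4$, by Lytchak, Nagano and Stadler [LNS]. Three constructions give smooth locally CAT(0) 4-manifolds with no nonpositively curved Riemannian metric.

* Davis, Januszkiewicz and Lafont [DJL] use a periodic 2-flat that is knotted at infinity.
* Stadler [Sta] uses patterns of incompressible tori.
* Sathaye [Sa] uses periodic 2-flats that are unknotted but linked at infinity. The universal cover is diffeomorphic to $\mathbb R^4$ and has boundary $S^3$.

All three arguments need $\mathbb Z^2$ subgroups. The paper [Sa] ends with the following question (compare the concluding remarks of [DJL]).

> Can one construct examples of smooth, locally CAT(−1) manifolds $M^n$ with the property that $\partial^\infty\tilde M$ is homeomorphic to $S^{n-1}$, but which do not support any Riemannian metric of non-positive sectional curvature?

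To my knowledge, no example was known in any dimension.

### New results

We answer the question in every dimension where examples can exist. A *Hadamard manifold* is a complete simply connected Riemannian manifold of nonpositive sectional curvature.

**Theorem A.** *For every $n\ge4$ there is a closed connected smooth $n$-manifold $M$ with the following properties.*

1. *$M$ carries a piecewise hyperbolic locally CAT(−1) metric. In particular, $\pi_1M$ is word hyperbolic and $\tilde M$ contains no flat plane.*
2. *$\tilde M$ is diffeomorphic to $\mathbb R^n$, and $\partial^\infty\tilde M$ is homeomorphic to $S^{n-1}$.*
3. *$\pi_1M$ has an infinite quasiconvex subgroup with property (T) that fixes a point whenever it acts isometrically on a Hadamard manifold.*
4. *No finite index subgroup of $\pi_1M$ embeds in the fundamental group of a complete Riemannian manifold of nonpositive sectional curvature, of any dimension, compact or not.*

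Thus no finite cover of $M$, and no product of $M$ with another manifold, is homotopy equivalent to a complete nonpositively curved Riemannian manifold.

For $n=4$ this strengthens the main theorem of [Sa] in two ways. The metric is locally CAT(−1), so there are no 2-flats at all. The conclusion (4) is also stronger, and it fails for the examples of [DJL] and [Sa]. Their fundamental groups are torsion-free subgroups of right-angled Coxeter groups, hence of some $GL_N(\mathbb Z)$, and so act freely and properly on $GL_N(\mathbb R)/O(N)$.

The main step is an embedding theorem. A *hyperbolic triangle complex* is a finite connected simplicial complex $Y$, which is a union of triangles, such that:

* the vertices are coloured by $A=\{1,2,3\}$, and adjacent vertices have different colours;
* there are integers $m_1,m_2,m_3\ge2$ with $\sum 1/m_i<1$ such that the link of each vertex of colour $i$ has girth at least $2m_i$.

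**Theorem B.** *Let $Y$ be a hyperbolic triangle complex and let $n\ge4$. There is a closed connected piecewise hyperbolic locally CAT(−1) PL $n$-manifold $M$ containing $Y$ as a locally convex subspace. The underlying topological manifold has a smooth structure for which $\tilde M$ is diffeomorphic to $\mathbb R^n$, and $\partial^\infty\tilde M\cong S^{n-1}$.*

### Method and credit

We take $Y$ with links of spectral gap greater than $1/2$. Then $\pi_1Y$ has property (T), by Ballmann–Świątkowski [BS] and Żuk [Zu]. It also has fixed points in Hadamard manifolds, by Wang [Wa] and Izeki–Nayatani [IN]. Section 2 gives an explicit $Y$ and reproves this known fact for it.

Hu's relative hyperbolization (see [Hu]) embeds polyhedra in locally CAT(0) manifolds. Relative strict hyperbolization [Be] gives relatively hyperbolic groups, but does not provide a locally CAT(−1) metric on the manifold. Manning and Ruffoni [MR] recently embedded 2-complexes with property (T) as locally convex subsets of negatively curved 3-dimensional pseudomanifolds. Those spaces are not manifolds, and their boundaries at infinity are Pontryagin spheres.

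To prove Theorem B we thicken $Y$ to a coloured complex (Section 3). We then replace each simplex by a face of one arithmetic hyperbolic manifold with corners (Sections 4 and 5). This follows the Williams construction used in [DJ] and the strict hyperbolization of Charney and Davis [CD]. The new feature is that our manifold with corners has an actual hyperbolic triangle as a face, so the replacement leaves $Y$ intact. The corners are then not all right angles, and Lemma 3.2 takes the place of Gromov's flag criterion.

We use the following standard facts from [BH].

* In a finite piecewise hyperbolic complex, small balls are balls in hyperbolic cones over the spaces of directions (Chapter I.7).
* Such a complex is locally CAT(−1) if and only if its tangent cones are CAT(0) (II.3.14, II.5.2).
* Gluing two complete CAT(0) spaces along isometric closed convex subsets gives a CAT(0) space (II.11.1).
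* A local isometric embedding of compact connected nonpositively curved spaces is $\pi_1$-injective and lifts to an isometric embedding of universal covers (II.4.14).

## 2. A triangle complex with a fixed point property

Let $q=11$, let $\mathbb F=\mathbb F_q$, and put $\varphi(x,y)=(xy,xy^2)\in\mathbb F^2$. Let $L$ be the bipartite graph on two copies of $\mathbb F\times\mathbb F^2$ in which $(x,\beta)$ in the first copy is joined to $(y,\alpha)$ in the second when $\alpha+\beta=\varphi(x,y)$. This is one of Wenger's graphs [We].

**Lemma 2.1.** *The graph $L$ is $q$-regular and has girth at least 8. Put $\lambda=1-\sqrt{2/q}>1/2$. Every map $F$ from its vertices to a Hilbert space, with mean $\bar F$, satisfies*
$$\sum_{\text{edges }ww'}|F(w)-F(w')|^2\ \ge\ \lambda q\sum_w|F(w)-\bar F|^2. \tag{2.1}$$

*Proof.* The neighbours of $(y,\alpha)$ form an affine line in $\mathbb F^3$ with direction $(1,y,y^2)$. So $L$ is the incidence graph of the points of $\mathbb F^3$ and the lines with these directions. It is $q$-regular and has no 4-cycle. A 6-cycle would give three distinct, linearly dependent vectors $(1,y,y^2)$, which the Vandermonde determinant excludes.

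On functions on the points, the square of the adjacency operator is
$$f\mapsto\sum_{y,t\in\mathbb F}f\big(\,\cdot+t(1,y,y^2)\big).$$
The additive character indexed by $(a_0,a_1,a_2)\in\mathbb F^3$ is an eigenfunction, with eigenvalue $q\cdot\#\{y:a_0+a_1y+a_2y^2=0\}$. This is at most $2q$ unless the character is trivial. So the second largest adjacency eigenvalue of $L$, counted with multiplicity, is at most $\sqrt{2q}$. This gives (2.1). ∎

Form a graph on $\mathbb Z/3\times\mathbb F\times\mathbb F^2\times\mathbb F^2$ by joining
$$(i,x,\alpha,\beta)\ \text{ to }\ (i+1,x',\alpha',\beta')\qquad\text{when}\qquad\beta+\alpha'=\varphi(x,x').$$
Fill in all triangles, colour each vertex by $i$, and let $Y_0$ be a connected component. (Closely related groups are studied in [CCKW].)

Fix a vertex of colour $i$. Its neighbours of colour $i+1$ are freely parametrized by $(x',\beta')$. Its neighbours of colour $i+2$ are freely parametrized by $(x'',\alpha'')$. Two such neighbours are adjacent exactly when $\beta'+\alpha''=\varphi(x',x'')$. So every vertex link is $L$, and $Y_0$ is a hyperbolic triangle complex with $m_1=m_2=m_3=4$.

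**Proposition 2.2.** *Let $G=\pi_1Y_0$. Every isometric action of a finite index subgroup of $G$ on a Hadamard manifold or real Hilbert space $H$ has a fixed point.*

*Proof.* First suppose that $G$ itself acts. Choose a set $V$ of orbit representatives for the vertices of $\tilde Y_0$. Equivariant maps $f$ from the vertices of $\tilde Y_0$ to $H$ are the points of the complete space $H^V$. Define a smooth function on $H^V$ by
$$E(f)=\sum d(f(v),f(w))^2,$$
with one term for each orbit of edges $vw$.

For $v\in V$ and each of its $N=2q^3$ neighbours $w$, put $F_v(w)=\exp_{f(v)}^{-1}f(w)$. The $v$-component of $\nabla E$ is $-2N\bar F_v$. Nonpositive curvature gives
$$|F_v(w)-F_v(w')|\le d(f(w),f(w')).$$
Apply (2.1) to $F_v$ and sum over $v\in V$. Each edge lies in $q$ triangles and has two endpoints, so
$$qE\ \ge\ \lambda q\Big(2E-N\sum_v|\bar F_v|^2\Big).$$
Hence $|\nabla E|^2\ge4N(2-1/\lambda)E$. Therefore $|\nabla\sqrt E|\ge b:=\sqrt{N(2-1/\lambda)}>0$ wherever $E>0$.

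Ekeland's variational principle gives an $f$ such that $\sqrt{E(g)}\ge\sqrt{E(f)}-\frac b2d(f,g)$ for all $g$. The gradient bound forces $E(f)=0$. So $f$ is constant, and its value is fixed by $G$.

Now let a finite index subgroup $G'$ act on $H$. The maps $\psi:G\to H$ with $\psi(g'g)=g'\psi(g)$ for all $g'\in G'$ form a copy of $H^{[G:G']}$. The group $G$ acts on it isometrically by right translation. A $G$-fixed map is constant, and its value is fixed by $G'$. ∎

## 3. Thickening

From now on fix a hyperbolic triangle complex $Y$ and an integer $n\ge4$.

**Lemma 3.1.** *$Y$ is a subcomplex of a finite $n$-dimensional simplicial complex $Q_0$ in which the link of every vertex of $Y$ is a PL $(n-1)$-sphere. If $n\ge5$, one can take $Q_0$ to be the boundary of a convex polytope.*

*Proof.* If $n\ge5$, any three vertices of a cyclic polytope of dimension $n+1$ span a face. Take such a polytope with enough vertices.

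Let $n=4$. We define a complex $K_\rho$ for each nonempty simplex $\rho$ of $Y$.

For the triangles $\sigma$, take disjoint oriented triangulated circles $K_\sigma$. For an edge $e$, take an oriented triangulated sphere with holes $K_e$ whose oriented boundary is $\bigsqcup_{\sigma\supset e}K_\sigma$. Choose it so that the boundary is a full subcomplex and all other vertices are new.

Let $v$ be a vertex. Each triangle at $v$ has two edges at $v$, so $\Sigma_v=\bigcup_{e\ni v}K_e$ is a closed surface. It is orientable: reverse the orientation of $K_{vw}$ for one of the two possible colours of $w$. Put
$$B_v=\bigcup_{\rho\supsetneq v}(\rho\setminus v)*K_\rho .$$
For each triangle $\sigma\ni v$, cut the edge $\sigma\setminus v$ at its midpoint $a_\sigma$. This exhibits $B_v$ as the union of the 3-balls
$$w*\Big(K_{vw}\cup\bigcup_{\sigma\supset vw}a_\sigma*K_\sigma\Big),$$
glued in pairs along the disjoint boundary discs $a_\sigma*K_\sigma$. So $B_v$ is a disjoint union of handlebodies with boundary $\Sigma_v$. They are orientable because $\Sigma_v$ is.

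Embed $B_v$ piecewise linearly in $S^3$, and let $K_v$ be the closure of the complement. Extend the triangulation of $\Sigma_v$ over $K_v$ so that $\Sigma_v$ is full and all other vertices are new. Set $Q_0=\bigcup_\rho\rho*K_\rho$. The link of $v$ in $Q_0$ is $K_v\cup B_v=S^3$. ∎

Subdivide $Q_0$ by starring at the barycentres of all simplices not in $Y$, in order of decreasing dimension. This leaves $Y$ unsubdivided and makes it a full subcomplex. The links of its vertices remain PL spheres. So we may assume that $Y$ is full in $Q_0$, which means that $\rho\cap Y$ is a simplex or empty for each simplex $\rho$ of $Q_0$.

Let $Q$ be the result of performing this subdivision once more. Its simplices are the sets
$$\tau\cup\{\hat\rho_1,\dots,\hat\rho_k\},\qquad\tau\subset\rho_1\subsetneq\dots\subsetneq\rho_k,\quad k\ge0. \tag{3.1}$$
Here $\tau$ is a possibly empty simplex of $Y$, the $\rho_j$ are simplices of $Q_0$ not in $Y$, and $\hat\rho$ is the barycentre of $\rho$.

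Let $I=A\sqcup\{s_0,\dots,s_n\}$. Extend the colouring of $Y$ to a colouring $c$ of the vertices of $Q$ by $c(\hat\rho)=s_{\dim\rho}$. The vertices of any simplex have distinct colours, and $Y$ is the full subcomplex on the vertices with colours in $A$.

Let $v$ be a vertex of $Y$ of colour $i$, and let $\theta\in[\pi/m_i,\pi)$. Make $\operatorname{Lk}_Q(v)$ piecewise spherical by giving length $\theta$ to the edges of $\operatorname{Lk}_Y(v)$ and length $\pi/2$ to all other edges. Let $C_\theta(v)$ be the Euclidean cone on this link. Each of its cells is an orthant, or the product of an orthant and a plane sector of angle $\theta$.

**Lemma 3.2.** *$C_\theta(v)$ is CAT(0).*

*Proof.* Let $C$ be the cone on $\operatorname{Lk}_Y(v)$. Every cycle in this graph has length at least $2m_i\theta\ge2\pi$, so $C$ is CAT(0).

Let $U$ be the poset of simplices of $Q_0$ that contain $v$ and are not in $Y$. For $\rho\in U$, let $D_\rho\subset C$ be the cone on $(\rho\cap Y)\setminus v$. It is the apex, a ray or a single sector, so it is closed and convex. If $\rho\subset\rho'$ then $D_\rho\subset D_{\rho'}$.

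For $U'\subset U$ define
$$C(U')=\big\{(y,z)\in C\times[0,\infty)^{U'}:\ \operatorname{supp}z\text{ is a chain, and }y\in D_\rho\text{ for all }\rho\in\operatorname{supp}z\big\},$$
with the induced length metric. Then $C(\emptyset)=C$, and $C(U)=C_\theta(v)$ by (3.1).

Suppose that $C(U')$ is CAT(0), and let $\rho\in U\setminus U'$. Let $R\subset C(U')$ consist of the points $(y,z)$ such that $y\in D_\rho$ and every element of $\operatorname{supp}z$ is comparable with $\rho$. Then
$$C(U'\cup\{\rho\})=C(U')\cup_{R\times\{0\}}\big(R\times[0,\infty)\big).$$
By the gluing theorem and induction, it suffices to show that the closed set $R$ is convex in $C(U')$.

Let $\operatorname{pr}:C\to D_\rho$ be the nearest point projection, which is 1-Lipschitz. Put $r(y,z)=(\operatorname{pr}y,z')$, where $z'$ is obtained from $z$ by setting to zero the coordinates not comparable with $\rho$. To see that $r(y,z)\in R$, let $\rho'\in\operatorname{supp}z'$.

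* If $\rho'\subset\rho$, then $y\in D_{\rho'}\subset D_\rho$, so $\operatorname{pr}y=y\in D_{\rho'}$.
* If $\rho\subset\rho'$, then $\operatorname{pr}y\in D_\rho\subset D_{\rho'}$.

Thus $r$ is a retraction of $C(U')$ onto $R$, and it does not increase lengths of paths. Geodesics in $C(U')$ are unique, so $R$ is convex. ∎

## 4. A hyperbolic manifold with corners that has a triangular face

Write $a\mapsto\bar a$ for the Galois conjugation of $\mathbb Q(\sqrt2)$. The pairs $(a,\bar a)$ are dense in $\mathbb R^2$. So we can choose angles $\theta_i\in[\pi/m_i,\pi/2]$, for $i\in A$, with
$$\theta_1+\theta_2+\theta_3<\pi,\qquad\cos\theta_i\in\mathbb Q(\sqrt2),\qquad\big|\overline{\cos\theta_i}\big|<\tfrac12 .$$
If $m_i=2$, take $\theta_i=\pi/2$.

Let $T\subset\mathbb H^2\subset\mathbb R^{2,1}$ be a triangle whose vertex $i$ has angle $\theta_i$. Let $u_i$ be the inward unit normal to the side opposite vertex $i$. Then $\langle u_j,u_k\rangle=-\cos\theta_i$ whenever $\{i,j,k\}=A$.

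Adjoin orthonormal vectors $u_{s_0},\dots,u_{s_n}$ orthogonal to $\mathbb R^{2,1}$. We obtain a basis $(u_i)_{i\in I}$ of $\mathbb R^{n+3,1}$. Let $\mathbb H=\mathbb H^{n+3}$ be the corresponding hyperbolic space containing $T$.

Let $\mathcal O=\mathbb Z[\sqrt2]$ and $\mathcal L=\bigoplus_i\mathcal Ou_i$. The conjugate of the Gram matrix of $(u_i)$ is strictly diagonally dominant with diagonal entries 1, so it is positive definite. By the standard compactness criterion for arithmetic groups [Mo, Chapters 5–6], the group $\Lambda_0$ of isometries of $\mathbb H$ preserving $\mathcal L$ is discrete and cocompact.

Only finitely many unit vectors $u\in\mathcal L$ have $u^\perp$ meeting a given compact subset of $\mathbb H$. Indeed, such vectors are bounded, and their conjugates are unit vectors for a definite form.

Fix a positive integer $D$ such that $D\langle u_i,u_j\rangle\in\mathcal O$ for all $i,j$. Let $\Lambda\subset\Lambda_0$ be the finite index subgroup acting trivially on $\mathcal L/\ell\mathcal L$, where the integer $\ell>2D$ is so large that:

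* **(a)** the unit vectors $u\in\mathcal L$ with $u^\perp\cap T\ne\emptyset$ are pairwise incongruent modulo $\ell$;
* **(b)** $\gamma T\cap T=\emptyset$ for all $\gamma\in\Lambda\setminus\{1\}$.

Each condition excludes only finitely many $\ell$. Since $\ell\ge3$, the group $\Lambda$ is torsion-free.

Call the hyperplanes $(\gamma u_i)^\perp\cap\mathbb H$, for $\gamma\in\Lambda$, the *walls of colour $i$*. The walls form a locally finite family. The next lemma is the usual congruence argument (compare [Mi] and [CD]).

**Lemma 4.1.** *If the walls with normals $\gamma u_i$ and $\gamma'u_j$ meet, then $\langle\gamma u_i,\gamma'u_j\rangle=\langle u_i,u_j\rangle$.*

*Proof.* The difference $\delta$ of the two sides lies in $(\ell/D)\mathcal O$. Since the walls meet, $|\delta|\le2$. Since the conjugate form is definite, $|\bar\delta|\le2$. A nonzero element of $(\ell/D)\mathcal O$ has $|\delta\bar\delta|\ge(\ell/D)^2>4$. So $\delta=0$. ∎

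It follows that each wall has only one colour, and that distinct walls of the same colour are disjoint.

The normals to the walls through a point $x$ lie in the positive definite space $x^\perp$. They have the same Gram matrix as the corresponding vectors $u_i$. The Gram matrix of $u_1,u_2,u_3$ is indefinite, so *no point lies on walls of all three colours in $A$*. Every principal submatrix that omits a colour of $A$ is positive definite, so the normals at $x$ are linearly independent.

The walls cut $\mathbb H$ into convex tiles. By (a), the only walls meeting $T$ are the $u_i^\perp$. So there is a closed tile $P\supset T$ which agrees near $T$ with $\{x:\langle x,u_i\rangle\ge0\text{ for all }i\}$. Let $\Lambda_P$ be its stabilizer in $\Lambda$, and put
$$X=P/\Lambda_P .$$
This is a hyperbolic manifold with corners. It is compact because $\Lambda$ is cocompact and the tiling is locally finite.

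For $x\in X$, let $J(x)$ be the set of colours $i$ such that a lift of $x$ lies on *no* wall of colour $i$. For $J\subset I$, define the closed face
$$X_J=\{x\in X:J(x)\subset J\}.$$
It may be disconnected or empty. We record what has been proved.

* **(X1)** $J(x)\cap A\ne\emptyset$ for every $x\in X$.
* **(X2)** The tangent cone of $X$ at $x$ is the orthogonal product of $\mathbb R^{|J(x)|-1}$ and a simplicial cone with unit edge vectors $e_j$, $j\notin J(x)$. For $J\supset J(x)$, the tangent cone of $X_J$ is $\mathbb R^{|J(x)|-1}\times\operatorname{cone}(e_j:j\in J\setminus J(x))$.
* **(X3)** The $e_j$ are pairwise orthogonal, with one exception. If $J(x)\cap A=\{i\}$, the two vectors indexed by $A\setminus\{i\}$ make angle $\theta_i$ or $\pi-\theta_i$. Both values lie in $[\pi/m_i,\pi)$.
* **(X4)** By (b), $T$ embeds in $X$ as a component of $X_A$. For $x\in T$, the set $J(x)$ is the vertex set of the smallest face of $T$ containing $x$.

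## 5. The manifold

Replace each simplex $\sigma$ of $Q$ by a copy of $X_{c(\sigma)}$:
$$M'=\Big(\bigsqcup_{\sigma\in Q}X_{c(\sigma)}\times\{\sigma\}\Big)\Big/\sim,$$
where $(x,\tau)\sim(x,\sigma)$ whenever $\tau\subset\sigma$ and $x\in X_{c(\tau)}$.

Each point of $M'$ has a unique representative $(x,\sigma)$ with $c(\sigma)=J(x)$, and we always use this one. By (X1), $\sigma$ contains a vertex of $Y$. The pieces containing the point are those indexed by the simplices that contain $\sigma$.

Refine the tiling of $\mathbb H$ by a Dirichlet tiling for $\Lambda$, and subdivide equivariantly. This gives a geodesic triangulation of $X$ in which every $X_J$ is a full subcomplex. It makes $M'$ a finite piecewise hyperbolic simplicial complex.

**Proposition 5.1.** *$M'$ is a closed locally CAT(−1) PL $n$-manifold, and it contains $Y$ as a locally convex subspace.*

*Proof.* By (X2), the tangent cone of $M'$ at $(x,\sigma)$ is
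$$\mathbb R^{\dim\sigma}\times\operatorname{Cone}(\operatorname{Lk}_Q\sigma), \tag{5.1}$$
where the cone on a simplex $\tau$ of the link is metrized as $\operatorname{cone}(e_j:j\in c(\tau))$.

Choose a vertex $v\in\sigma\cap Y$. Since $\operatorname{Lk}_Q(v)$ is a PL $(n-1)$-sphere, $\operatorname{Lk}_Q\sigma$ is a PL sphere of dimension $n-1-\dim\sigma$. So every space of directions of $M'$ is a PL $(n-1)$-sphere, and $M'$ is a closed PL $n$-manifold.

If $v$ is the only vertex of $\sigma$ in $Y$, let $\theta$ be the exceptional angle at $x$ given by (X3). Otherwise all the $e_j$ are orthogonal, and we put $\theta=\pi/2$. In both cases (5.1) is isometric, cell by cell, to the tangent cone of $C_\theta(v)$ at a relative interior point of the cone on $\sigma\setminus v$. (This point is the apex if $\sigma=v$.) By Lemma 3.2, the cone (5.1) is CAT(0). So $M'$ is locally CAT(−1).

By (X4), the points $(x,\sigma)$ with $x\in T$ form a copy of $Y$ in which each triangle is a copy of $T$. At such a point the tangent cone of $Y$ is $\mathbb R^{\dim\sigma}\times\operatorname{Cone}(\operatorname{Lk}_Y\sigma)$. Setting to zero the coordinates along the $e_j$ with $j\notin A$ retracts (5.1) onto this subcone. By (X3) the retraction is an orthogonal projection on each cell, so it does not increase lengths.

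Hence the inclusion of tangent cones is an isometric embedding, and so preserves angles between directions. Small balls are hyperbolic cones over the spaces of directions. Therefore $Y\to M'$ is a local isometric embedding. ∎

Let $M$ be the component of $M'$ that contains $Y$.

**Proposition 5.2.** *$M$ admits a smooth structure, which for $n=4$ is compatible with its PL structure.*

*Proof.* Every PL 4-manifold has a compatible smooth structure, unique up to diffeomorphism (see [HM]). So let $n\ge5$. We show that $M\times\mathbb R^I$ is homeomorphic to an open subset of a smooth manifold. The product structure theorem [KS, Essay I, §5] then implies that $M$ is smoothable.

*Step 1: $M'$ is a zero set.* By Lemma 3.1, $Q$ subdivides the boundary of a convex polytope in $\mathbb R^{n+1}$. Place the origin in its interior. Let $(\epsilon_i)$ be the standard basis of $\mathbb R^I$. Define $p:\mathbb R^{n+1}\to[0,\infty)^I$ to be linear on the cone over each simplex of $Q$, with $p(w)=\epsilon_{c(w)}$ for each vertex $w$.

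For a wall $W$, let $d_W$ be the signed distance to $W$ that is nonnegative on $P$. Choose a smooth nondecreasing function $h$ with $h(s)=s$ near $0$ and $h(s)=1$ for $s\ge1$. Let $t_i$ be the product of the functions $h\circ d_W$ over all walls of colour $i$. Locally, only finitely many factors differ from 1. We obtain a smooth map $t=(t_i):\mathbb H/\Lambda_P\to\mathbb R^I$.

At $x\in X$ we have $\operatorname{supp}t(x)=J(x)$, and the differentials $dt_i$ with $i\notin J(x)$ are independent. In a small open neighbourhood $X^+$ of $X$, the set where all $t_i\ge0$ is exactly $X$. Define
$$\Phi:X^+\times\mathbb R^{n+1}\to\mathbb R^I,\qquad\Phi(x,y)=t(x)-p(y).$$
The map $(x,\sigma)\mapsto\big(x,\sum_{w\in\sigma}t_{c(w)}(x)\,w\big)$ is a continuous bijection from the compact space $M'$ onto $\Phi^{-1}(0)$. We use it to identify these spaces.

*Step 2: a product neighbourhood.* For each $n$-simplex $\tau$ of $Q$, let $\Phi_\tau$ be the smooth map obtained from $\Phi$ by replacing $p$ with the linear extension of its restriction to the cone on $\tau$. Call a smooth vector field $\xi$ *$i$-good* if, for every $\tau$, we have $d\Phi_\tau(\xi)=\epsilon_i$ at all points $(x,y)$ of its domain with $y$ in the cone on $\tau$.

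Such fields exist near any point $(x,\sigma)$ of $M'$, because only simplices $\tau\supset\sigma$ matter there. For $i\in J(x)$, take the constant field $\xi_i=(0,-w)$, where $w$ is the vertex of $\sigma$ of colour $i$. For $i\notin J(x)$, choose a local field $\zeta$ on $X^+$ with $dt_j(\zeta)=\delta_{ij}$ for all $j\notin J(x)$, and take
$$\xi_i=(\zeta,0)-\sum_{j\in J(x)}dt_j(\zeta)\,\xi_j .$$
A partition of unity now gives, for each $i$, an $i$-good field on a neighbourhood of $M'$.

Let $\phi_i^s$ be its flow. Along a flow line, $\Phi$ is a continuous selection from finitely many smooth functions, each of which has derivative $\epsilon_i$ on the closed set where it applies. Hence $\Phi(\phi_i^s(z))=\Phi(z)+s\epsilon_i$.

Number the elements of $I$ from $1$ to $k=n+4$. For small $\eta>0$, consider
$$M\times(-\eta,\eta)^k\to X^+\times\mathbb R^{n+1},\qquad(z,a)\mapsto\phi_1^{a_1}\cdots\phi_k^{a_k}(z).$$
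This continuous map is injective, since $\Phi$ recovers $a$ and reversing the flows recovers $z$. Both sides are manifolds of dimension $2n+4$. By invariance of domain it is an open embedding. ∎

## 6. The universal cover

The next proposition is the piecewise hyperbolic form of theorems of Stone [Sto] and Davis–Januszkiewicz [DJ, §3b]. These are usually stated for piecewise Euclidean metrics, so we include a proof. The first part uses a collapsing argument in the style of [AB], and the second follows [DJ].

**Proposition 6.1.** *Let $Z$ be the universal cover of a closed piecewise hyperbolic locally CAT(−1) PL $n$-manifold, $n\ge4$. Then $Z$ is PL homeomorphic to $\mathbb R^n$, and $\partial^\infty Z\cong S^{n-1}$.*

*Proof.* A segment in a simplex is a local geodesic, and hence a geodesic. So closed and open simplices are convex, both in $Z$ and in CAT(1) piecewise spherical simplicial complexes.

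*The PL type.* Let $K$ be either $Z$, with $r>0$ arbitrary, or a finite CAT(1) piecewise spherical simplicial complex, with $r=\pi/2$. For $o\in K$, let $N(K,o,r)$ be the full subcomplex of the barycentric subdivision spanned by the barycentres of the simplices $\sigma$ with $d(o,\sigma)<r$. We claim that it is collapsible, and argue by induction on $\dim K$.

Add the barycentres in order of increasing $d(o,\sigma)$, breaking ties by increasing dimension. The first comes from the smallest simplex containing $o$. Let $\sigma$ be a later simplex, let $x$ be its unique point nearest to $o$, and let $\tau$ be the smallest face of $\sigma$ containing $x$. The earlier neighbours of $\hat\sigma$ come from the proper faces of $\sigma$ containing $\tau$, and from the simplices $\rho\supset\sigma$ with $d(o,\rho)<d(o,\sigma)$.

If $\tau\ne\sigma$, these neighbours span a cone with apex $\hat\tau$. If $\tau=\sigma$, the direction $\xi$ from $x$ to $o$ is orthogonal to $\sigma$, so it lies in $\operatorname{Lk}\sigma$. By the first variation formula and convexity, $d(o,\rho)<d(o,\sigma)$ exactly when $\rho$ contains a direction at angle less than $\pi/2$ from $\xi$. So the earlier neighbours span $N(\operatorname{Lk}\sigma,\xi,\pi/2)$, which is collapsible by induction.

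Each step therefore attaches a cone along a collapsible base, and such a cone collapses onto its base. This proves the claim.

A regular neighbourhood of a collapsible polyhedron in a PL manifold is a ball [RS, Chapter 3]. So $Z$ is an increasing union of PL $n$-balls, each in the interior of the next. The PL annulus theorem gives $Z\cong\mathbb R^n$.

*Metric spheres.* Fix $o\in Z$. Put $f=d(o,\cdot)$ and $S_r=f^{-1}(r)$. Call $r>0$ *regular* if it is not the distance from $o$ to a simplex. The other radii form a discrete set. We show that $S_r$ is a closed $(n-1)$-manifold for regular $r$.

Let $x\in S_r$ lie in the open simplex $\sigma$. By regularity and convexity, there is a nearby $x_1\in\sigma$ with $f(x_1)<f(x)$. Hyperbolic translation along the line $xx_1$, performed in each simplex containing $\sigma$, defines a local flow near $x$. It has a cross-section that is an open cone on an $(n-2)$-sphere.

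Close to $x$, the direction of the flow is close to the direction towards $x_1$. Since $f$ is convex and 1-Lipschitz, it strictly decreases along the flow there. So $S_r$ is locally the graph of a continuous function on the cross-section.

*Geodesic contractions.* Fix $r$. For $0<f(x)\le r$, put $F_x=\{y\in S_r:x\in[o,y]\}$. We show that $F_x$ is cell-like.

Let $\xi$ be the direction from $x$ to $o$. The directions in which $[o,x]$ extends form the complement $\operatorname{Sh}(x)$ of the open $\pi$-ball about $\xi$ in the space of directions. In a CAT(1) piecewise spherical PL sphere, an open $\pi$-ball is an open cell [DJ, §3b]. So $\operatorname{Sh}(x)$ is nonempty and cellular.

We induct on the largest number $k(x)$ of open simplices met by a segment $[x,y]$ that extends $[o,x]$ within the closed $r$-ball. The case $x\in S_r$ is trivial. Otherwise let $\sigma$ be the open simplex containing $x$.

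If $\xi$ is tangent to $\sigma$, the extension is unique until it reaches $S_r$ or leaves $\sigma$, at some point $x'$. Then $F_x=F_{x'}$, and either this set is a point or $k(x')<k(x)$.

If $\xi$ is not tangent to $\sigma$, then no direction in $\operatorname{Sh}(x)$ is tangent to $\sigma$. The endpoints $x'$ of the extensions of a small fixed length form a copy of $\operatorname{Sh}(x)$, and they satisfy $k(x')<k(x)$. So $F_x$ maps onto $\operatorname{Sh}(x)$ with cell-like fibres $F_{x'}$. A cell-like map between finite-dimensional compacta is a shape equivalence [Sh]. Thus $F_x$ is cell-like.

*The boundary.* For regular $r>s$, we have shown that the geodesic contraction $S_r\to S_s$ is a cell-like map between closed $(n-1)$-manifolds. Such a map is a uniform limit of homeomorphisms. This is [Si] for $n\ge6$, [Qu] for $n=5$, and [Ar] together with the Poincaré conjecture for $n=4$.

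Small metric spheres are homeomorphic to $S^{n-1}$, so all regular ones are. The boundary $\partial^\infty Z$ is their inverse limit along a sequence of radii tending to infinity. By Brown's theorem on inverse limits of near-homeomorphisms [Br], it is homeomorphic to $S^{n-1}$. ∎

## 7. Proofs of the theorems

*Proof of Theorem B.* Propositions 5.1, 5.2 and 6.1 give everything except the diffeomorphism type of $\tilde M$. For $n=4$, the smooth structure on $\tilde M$ is compatible with the standard PL structure of $\mathbb R^4$, so it is standard. For $n\ge5$, every smooth manifold homeomorphic to $\mathbb R^n$ is diffeomorphic to it [Stl]. ∎

*Proof of Theorem A.* Apply Theorem B to the complex $Y_0$ of Section 2. This gives (1) and (2).

Since $Y_0$ is locally convex in $M$, it is aspherical, and $G=\pi_1Y_0$ is a quasiconvex subgroup of the torsion-free group $\pi_1M$. The graph $L$ has $2q^3$ vertices and $q^4$ edges. So if $Y_0$ has $\nu$ vertices, then
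$$\chi(Y_0)=\nu\,(1-q^3+q^4/3)>1 .$$
Thus $Y_0$ is not contractible. Hence $G$ is nontrivial, and therefore infinite.

By Proposition 2.2, $G$ has a fixed point in every isometric action on a Hadamard manifold or a real Hilbert space. The Hilbert space case is equivalent to property (T), by the Delorme–Guichardet theorem. This proves (3).

Finally, suppose that a finite index subgroup $\Gamma$ of $\pi_1M$ embeds in $\pi_1N$, where $N$ is a complete Riemannian manifold of nonpositive sectional curvature. Then the infinite group $\Gamma\cap G$ acts freely and isometrically on the Hadamard manifold $\tilde N$. It has finite index in $G$, so this contradicts Proposition 2.2. This proves (4). ∎
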